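\documentclass[12pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\def\F{\mathbb F}
\def\C{\mathbb C}
\def\K{\mathcal K}

\begin{document}

\title[Optimal sup-norm bounds on a general curve]{Optimal sup-norm bounds for automorphic forms on $GL_n$ over the function field of a general curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the sup-norm problem for unramified cusp forms with full monodromy on $GL_n$ over the function field of a general curve of large genus. At every stable bundle, such a form exceeds its root mean square by at most a factor independent of the constant field, and we determine the best factor asymptotically. At other bundles the only further loss is the square root of the number of automorphisms modulo scalars. These bounds come from a sharp vanishing theorem for the stalks of Hecke eigensheaves, which we prove for opers and then transport using the mapping class group. On an arbitrary curve we prove a bound of the same strength in mean square over the forms.
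\end{abstract}

\maketitle

\section{Introduction}

Unramified cusp forms are known to take large values for two reasons. Functorial lifts can concentrate on special subvarieties \cite{RS,BrM}, and forms can peak high in the cusp \cite{BT}. The hope behind the conjectures of \cite{IS,Sar} is that, apart from such effects, a form is nowhere much larger than its average size. We prove this in every rank over the function field of a general curve.

An unramified form on $GL_n$ over $\F_q(X)$ is a function on the rank $n$ vector bundles $M$ on the curve $X$. With $g$ the genus of $X$, put
\[ a(M)=\dim \End(M)-1,\qquad r=\prod_{i=2}^n i^{(2i-1)(g-1)}. \]

\begin{theorem}\label{main}
For each $n\geq 2$ there is $g_0(n)$ such that, for $g\geq g_0(n)$, the moduli stack of genus $g$ curves over $\mathbb Z$ has a dense open substack $\mathcal U$ with the following property. Let $\F_q$ be a finite field, let $X\in\mathcal U(\F_q)$, and let $f$ be an $L^2$-normalized unramified cuspidal eigenform on $GL_n$ over $\F_q(X)$ with full monodromy. Then
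\begin{equation}\label{stable}
|f(M)|\leq r\left(\frac{\zeta_X(2)\cdots\zeta_X(n)}{L(1,\ad f)}\right)^{1/2}=r+O(q^{-1/2})
\end{equation}
whenever $a(M)=0$, in particular for all geometrically stable $M$. For arbitrary $M$,
\begin{equation}\label{all}
|f(M)|=O\bigl(q^{a(M)/2}\bigr).
\end{equation}
The implied constants depend only on $n$ and $g$.
\end{theorem}

The terms are defined in Subsection \ref{notation}. Our $L^2$-norm uses a probability measure. Full monodromy means that the Zariski closure of the Langlands parameter contains $SL_n$, so that $f$ is not, up to twist, a lift from a smaller group.

To compare with earlier work, let $V$ be the volume of the arithmetic quotient, which here is about $q^{(n^2-1)(g-1)}$. The local bound at a stable bundle is $O(V^{1/2})$. For $GL_2$ over $\mathbb Q$ with squarefree level, amplification gives $V^{1/3+\epsilon}$ \cite{HT}, and theta functions give $V^{1/4+\epsilon}$ \cite{KNS}. Sawin \cite{Saw}, whose geometric approach is our starting point, obtained $V^{1/4+O(1/\log q)}$ for $GL_2$ over $\F_q(T)$ with squarefree level. In higher rank, amplification saves a small power over the local bound in the spectral aspect \cite{BM}. The bound \eqref{stable} has exponent zero as $q$ grows, and $r\leq V^{\log n/\log q}$. Both parts of Theorem \ref{main} are sharp, and a condition on monodromy is needed.

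\begin{proposition}\label{sharp}
\begin{enumerate}
\item In Theorem \ref{main}, let $f_m$ be the $L^2$-normalized base change of $f$ to $\F_{q^m}(X)$. Then $\limsup_m\max_{a(M)=0}|f_m(M)|=r$.
\item On any curve, an $L^2$-normalized absolutely cuspidal eigenform satisfies $|f(M)|\asymp q^{a(M)/2}$ at $M=\mathcal O\oplus\Omega\oplus\dots\oplus\Omega^{n-1}$.
\item If moreover $n=4$, $g\geq4$, the parameter of $f$ takes values in $Sp_4$, and $q$ is large in terms of $g$, then $|f(M)|\geq \frac12 q^{(g-3)/2}q^{a(M)/2}$ for some $M$.
\end{enumerate}
\end{proposition}

In large characteristic, $\mathcal U$ contains all but a proportion $O(1/q)$ of the curves over $\F_q$, by the Lang--Weil estimate. But we do not describe $\mathcal U$, and it may have no points over a given field. So Theorem \ref{main} does not settle the problem for fixed $q$ and growing genus, which is the analogue of the regime in \cite{Saw}. For special curves and small characteristics we have the following substitute.

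\begin{theorem}\label{average}
Let $X$ be any curve of genus $g\geq2$ over any finite field $\F_q$. Let $f$ run over the $L^2$-normalized absolutely cuspidal unramified eigenforms on $GL_n$, up to scalars and twists by characters of the degree. Then
\[ \sum_f\ \max_M\ q^{-a(M)}|f(M)|^2=O\bigl(q^{n^2(g-1)+1}\bigr). \]
\end{theorem}

The number of terms is $(1+O(q^{-1/2}))q^{n^2(g-1)+1}$ by \cite{Yu}. Thus \eqref{all} holds in mean square, with the maximum over $M$ taken before averaging.

\subsection{Stalks of Hecke eigensheaves}

For an irreducible local system $E$ of rank $n$, let $\Aut_E$ be the perverse Hecke eigensheaf on $\Bun_n$ of \cite{FGV,Ga}. Put $A_E=\Aut_E[-n^2(g-1)]$, so that $A_E$ lives in degrees $\geq0$.

Sawin \cite[\S1.1]{Saw} asked in which degrees the stalks of an eigensheaf vanish, and observed that the answer controls sup-norms. He showed that nilpotent singular support forces $\mathcal H^i(A_E)_M=0$ when $i$ exceeds the dimension of the cone of nilpotent Higgs fields on $M$. This dimension is at least $g-2$ for some stable bundles of rank two. We show that on a general curve the range of degrees is governed by automorphisms instead.

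\begin{theorem}\label{stalks}
For $g\geq g_0(n)$ there is a dense open substack $U\subseteq\mathcal M_{g,\C}$ such that, for every $X\in U$, every local system $E$ on $X$ with full monodromy, and every $M$,
\[ \mathcal H^i(A_E)_M=0\ \text{ for } i>a(M),\qquad \dim\mathcal H^0(A_E)_M\leq r,\qquad \sum_i\dim\mathcal H^i(A_E)_M=O(1). \]
\end{theorem}

In particular, on the stable locus the intersection complex $A_E$ is an ordinary sheaf.

The proof fixes $M$ and varies $E$. The local systems that violate the vanishing statement form a closed subset of the representation variety. It is a proper subset, because the eigensheaves of opers have short resolutions. If the pair $(X,M)$ deforms with the curve without changing its singularity type, the subset is also stable under a finite index subgroup of the mapping class group. Such a subset cannot contain a Zariski dense representation.

Computing at an oper and then moving in the Betti moduli space is how Gaitsgory and Raskin \cite[\S6]{GR} find characteristic cycles. Our use of $\mathcal D$-modules to get generic vanishing parallels Schnell's on abelian varieties \cite{Sch}.

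\subsection{Notation}\label{notation}

Curves are smooth, projective and geometrically connected, of genus $g\geq2$, with canonical bundle $\Omega$. An \emph{eigenform} is a nonzero cuspidal function on $\Bun_n(\F_q)$ that is an eigenfunction of all Hecke operators and has unitary central character. It is \emph{$L^2$-normalized} if
\[ \sum_{0\leq\deg M<n}\frac{|f(M)|^2}{\#\Aut(M)}=\sum_{0\leq\deg M<n}\frac1{\#\Aut(M)}. \]

Fix a prime $\ell\nmid q$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\C$. By \cite{Laf}, $f$ corresponds to an irreducible lisse Weil sheaf $E$ of rank $n$, pure of weight $0$. We call $f$ \emph{absolutely cuspidal} if $E$ is geometrically irreducible. We say that $f$, or $E$, has \emph{full monodromy} if the geometric monodromy group contains $SL_n$. Since $SL_n$ is perfect, it is equivalent to ask this of the arithmetic monodromy group. We write $L(s,\ad f)$ for the $L$-function of the trace zero endomorphisms of $E$.

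For absolutely cuspidal $f$, we Tate twist $A_E$ to be pure of weight $0$ and write $t_E$ for its trace function. By multiplicity one, $f$ is proportional to $t_E$. If $f$ is $L^2$-normalized, Lemma \ref{norm} gives
\begin{equation}\label{kappa}
|f|=\kappa\,|t_E|,\qquad \kappa=\left(\frac{\zeta_X(2)\cdots\zeta_X(n)}{L(1,\ad f)}\right)^{1/2}.
\end{equation}
By the Riemann hypothesis \cite{WeilII}, $\kappa^{\pm1}=1+O(q^{-1/2})$.

\subsection{Plan of paper}

Section \ref{kernel} expresses the stalks of $A_E$ through a complex that does not depend on $E$ and varies constructibly with $X$ and $M$. Section \ref{opers} proves the vanishing for opers. It is the only place where we invoke the categorical geometric Langlands correspondence, and only over $\C$. Section \ref{mcg} treats the mapping class group. Section \ref{conclusion} proves Theorems \ref{stalks} and \ref{main}. Section \ref{averaging} proves Theorem \ref{average}, independently of Sections \ref{opers}--\ref{conclusion}. The appendix contains the calculations with Whittaker expansions.

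\section{Stalks as cohomology of powers of the curve}\label{kernel}

We recall what we need from \cite{FGV}. That paper assumes a vanishing conjecture, which is proved there over finite fields and in \cite{Ga} in general. Over $\C$ one uses $\mathcal D$-modules, with the exponential module in place of the Artin--Schreier sheaf $\mathcal L_\psi$. We write $\Lambda$ for the coefficient field.

Let $\Coh_0^d$ be the stack of torsion sheaves of length $d$. The stack of complete flags of such sheaves maps to $\Coh_0^d\times X^d$, and is a small resolution of its image $\Coh_0^d\times_{X^{(d)}}X^d$. The direct image $\mathcal S$ of the constant sheaf is therefore the intersection complex of that image, and so is $S_d$-equivariant. Laumon's sheaf on $\Coh_0^d$ is
\begin{equation}\label{laumon}
\mathcal L_E=\bigl(R\mathrm{pr}_{1*}(\mathcal S\otimes \mathrm{pr}_2^*E^{\boxtimes d})\bigr)^{S_d}.
\end{equation}

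Write $\deg M=d+n(n-1)(g-1)$. Given a nonzero map $s:\Omega^{n-1}\to M$, let $Q$ be the scheme of chains of subsheaves $0=M_0\subset M_1\subset\dots\subset M_n\subseteq M$ with isomorphisms $\Omega^{n-i}\cong M_i/M_{i-1}$, the first of which is $s$. Let $\alpha:Q\to\Coh_0^d$ send a chain to $M/M_n$. Let $\mu:Q\to\mathbb A^1$ be the sum of the classes of the extensions $M_{i+1}/M_{i-1}$ in $H^1(X,\Omega)$.

By \cite[\S3.1, Lemma 3.3, \S6, \S9]{FGV} there is $d_0=d_0(n,g)$ such that the following holds for $d\geq d_0$ and $E$ geometrically irreducible. If $\Hom(M,\Omega^{n+2})\neq0$, the stalk of $A_E$ at $M$ vanishes. Otherwise a nonzero $s$ exists, and for any choice of $s$,
\begin{equation}\label{fgv}
(A_E)_M\cong R\Gamma_c(Q,\alpha^*\mathcal L_E\otimes\mu^*\mathcal L_\psi)[c](c/2),\qquad c=(n-1)d-\sum_{i<j}\chi(\Omega^{j-i}).
\end{equation}

Call $M$ \emph{admissible} if $d_0\leq d<d_0+n$ and $\Hom(M,\Omega^{n+2})=0$. Tensoring $M$ with a line bundle does not change $a(M)$, $|f(M)|$ or the dimensions of the stalk cohomology. Curves over finite fields have line bundles of degree one. So it suffices to consider admissible bundles, and we may treat the $n$ values of $d$ one at a time.

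We remove $\psi$ using the kernel of Laumon's homogeneous Fourier transform \cite{La2}. Let $j:\mathbb A^1\setminus\{1\}\to\mathbb A^1$ be the inclusion. For $z=(X,M,s)$ define an $S_d$-equivariant complex on $X^d$ by
\[ \K_z=R\mathrm{pr}_{2!}\bigl((\alpha\times\mathrm{id})^*\mathcal S\otimes\mathrm{pr}_1^*\mu^*Rj_*\Lambda\bigr), \]
where the projections are those of $Q\times X^d$. For any local system $E$, put
\[ h^i(z,E)=\dim H^{i+c}(X^d,\K_z\otimes E^{\boxtimes d})^{S_d}, \]
with cohomology taken over an algebraically closed field.

\begin{lemma}\label{formula}
If $E$ is geometrically irreducible of rank $n$ and $M$ is admissible, then $\dim\mathcal H^i(A_E)_M=h^i(z,E)$. Over a finite field, $t_E(M)$ is the trace of Frobenius on $R\Gamma(X^d,\K_z\otimes E^{\boxtimes d})^{S_d}[c](c/2)$. For any $E$, tensoring with a rank one local system does not change $h^i(z,E)$.
\end{lemma}

\begin{proof}
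Let $t\in\mathbb G_m$ act on $Q$ by scaling the $i$th isomorphism by $t^{i-1}$. This preserves $\alpha$ and scales $\mu$ with weight $\pm1$. Hence $\mathcal G=R\mu_!\alpha^*\mathcal L_E$ is $\mathbb G_m$-equivariant, and the simple constituents of its perverse cohomology sheaves are $\delta_0$ and $\Lambda[1]$.

The functors $R\Gamma_c(\mathbb A^1,-\otimes\mathcal L_\psi)$ and $R\Gamma_c(\mathbb A^1,-\otimes Rj_*\Lambda)$ both send $\delta_0$ to $\Lambda$ and kill $\Lambda[1]$. So for either functor, the $i$th cohomology of its value on $\mathcal G$ has dimension equal to the multiplicity of $\delta_0$ in ${}^p\mathcal H^i(\mathcal G)$. In both cases the trace of Frobenius is the trace on $\mathcal G_0$ minus the trace on $\mathcal G_1$. The first two claims now follow from \eqref{laumon}, \eqref{fgv}, base change and the projection formula.

The support of $\K_z$ lies over a single complete linear system in $X^{(d)}$. If $\chi$ has rank one, $\chi^{\boxtimes d}$ descends to a local system on $X^{(d)}$, which is trivial on this projective space. This gives the last claim.
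\end{proof}

Let $B$ be the Hilbert scheme of smooth tricanonical curves of genus $g$ over $\mathbb Z[1/\ell]$. Let $S\to B$ be the quasiprojective scheme classifying an admissible $M$ of the given degree, a basis of $H^0(M)$, and a nonzero $s$. Both schemes are irreducible, and $S\to B$ is smooth with geometrically irreducible fibers. Every admissible pair $(X,M)$ of this degree over a field of characteristic different from $\ell$ comes from a point of $S$ over that field.

The definition of $\K_z$ makes sense over $S$ and commutes with base change. It gives a complex $\K$ on the $d$th fiber power $p:\mathcal X^d\to S$ of the universal curve.

\begin{lemma}\label{family}
\begin{enumerate}
\item There is a finite partition of $S$ into integral locally closed subschemes $S_\beta$ such that $a(M)$ is constant on $S_\beta$, the restriction of $\K$ is universally locally acyclic over $S_\beta$, and the reduced geometric fibers of $S_\beta\to B$ are smooth.
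\item Over a dense open $B^\circ\subseteq B$, the complex $\K$ has an $S_d$-equivariant structure inducing the given one on each $\K_z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each condition in (1) holds on a dense open subset of any integral subscheme of $S$. For the second this is \cite[Th\'eor\`eme 2.13]{Fin}, applied to the reduction modulo $\ell$ of the natural integral model of $\K$. For the third it is generic smoothness after a radicial base change. Noetherian induction gives (1).

For (2) it suffices to treat $\mathcal S$. On the generic fiber, $\mathcal S$ satisfies the support and cosupport conditions of an intersection complex for some $S_d$-stable stratification. By generic base change \cite[Th\'eor\`eme 1.9]{Fin}, the stratification and these conditions extend over some $B^\circ$. There $\mathcal S$ is the intermediate extension, for the corresponding glued $t$-structure, of the constant sheaf on the open stratum. So the equivariant structure of that constant sheaf extends uniquely. The same uniqueness on each fiber shows that we recover the given structure.
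\end{proof}

Since $p$ is proper, (1) has the following consequence. For any $T\to S_\beta$ and any lisse sheaf $E$ on $\mathcal X_T$, the sheaves $R^ip_*(\K\otimes E^{\boxtimes d})$ are lisse on $T$. The partition does not depend on $E$.

\section{Vanishing for opers}\label{opers}

In this section $X$ is any complex curve. We use two results on the derived category $\mathcal C$ of $\mathcal D$-modules on $\Bun_n$ with singular support in the nilpotent cone.

First, by \cite[\S14 and Corollary 16.5.6]{AGKRRV}, Hecke eigensheaves lie in $\mathcal C$, and objects of $\mathcal C$ have regular singularities. Moreover $\mathcal C=\bigoplus_\sigma\mathcal C_\sigma$, where $\sigma$ runs over semisimple local systems of rank $n$. The Hecke functor acts on $\mathcal C_\sigma$ through the universal local system with semisimplification $\sigma$. In particular, an eigensheaf with irreducible eigenvalue $E$ lies in $\mathcal C_E$.

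Second, for irreducible $E$, the geometric Langlands equivalence \cite{GR,GLC} identifies $\mathcal C_E$ with the category of quasicoherent sheaves on the formal neighborhood of $E$ in the stack of local systems. By \cite[\S6]{GR}, the skyscraper at $E$ corresponds, up to shift, to a $\mathcal D$-module $F_E$ that is simple on each component of $\Bun_n$. Its characteristic cycle is the zero fiber of the Hitchin map.

\begin{lemma}\label{unique}
Let $E$ be irreducible of rank $n$.
\begin{enumerate}
\item On each quasicompact open substack of a component of $\Bun_n$, any holonomic $\mathcal D$-module that is a Hecke eigensheaf for $E$ is an iterated extension of copies of $\Aut_E$.
\item We have $\dim\mathcal H^0(A_E)_M\leq r$ for all $M$. Equality holds if $M$ is very stable, that is, has no nonzero nilpotent Higgs field.
\end{enumerate}
\end{lemma}

\begin{proof}
The components of $F_E$ generate $\mathcal C_E$ under shifts and colimits. So they are the only simple subquotients of the cohomology modules of its objects. Applying this to $\Aut_E$ shows that $\Aut_E\cong F_E$ on each component, and (1) follows.

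Very stable bundles form a dense open substack \cite{La1}, on which $A_E$ is a local system $\mathcal V$. Its rank is the multiplicity of the zero section in the characteristic cycle. This is the length of the zero fiber of the Hitchin map
\[ H^0(X,\mathcal End(M)\otimes\Omega)\to\bigoplus_{i=1}^n H^0(X,\Omega^i) \]
at a very stable $M$, which is $\prod_i i^{h^0(\Omega^i)}=r$ by B\'ezout's theorem. As $A_E$ is the intersection complex of $\mathcal V$, the sheaf $\mathcal H^0(A_E)$ is the ordinary direct image of $\mathcal V$. Since $\Bun_n$ is smooth, its stalks have dimension at most $r$.
\end{proof}

\begin{proposition}\label{generic}
For each $M$ there is an irreducible $E$ such that $\mathcal H^i(A_E)_M=0$ for all $i>a(M)$.
\end{proposition}

\begin{proof}
Let $\mathcal Y=\Bun_{PGL_n}$, and let $\mathcal Z$ be the ring of functions on the affine space of $SL_n$-opers for a fixed theta characteristic. Beilinson and Drinfeld construct an action of $\mathcal Z$ on the $\mathcal D$-module $\mathcal N$ induced from a certain line bundle on $\mathcal Y$. They prove that $\mathcal N$ is flat over $\mathcal Z$. For each oper $\sigma$, they prove that $\mathcal N_\sigma=\mathcal N\otimes_{\mathcal Z}\C_\sigma$ is a holonomic Hecke eigensheaf with full support, whose eigenvalue is the irreducible local system underlying $\sigma$ \cite[\S3.1, Proposition 5.1.2, Theorem 5.4.5]{BD}.

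Put $a=a(M)$. Choose a smooth chart $T\to\mathcal Y$ and a point $t$ over $M$. Cutting $T$ down, we may assume that its tangent space at $t$ maps isomorphically to $H^1(X,\ad M)$. Then the relative dimension is $h^0(\ad M)=a$. Near $t$, the restriction $\mathcal N_T$ has the Spencer resolution
\[ 0\to\mathcal D_T\otimes{\textstyle\bigwedge^a}\Theta_{T/\mathcal Y}\to\dots\to\mathcal D_T\otimes\Theta_{T/\mathcal Y}\to\mathcal D_T\to\mathcal N_T\to0. \]
This is exact because its associated graded is the Koszul complex of $T^*\mathcal Y\times_{\mathcal Y}T\subset T^*T$, which is a complete intersection for $g\geq2$ \cite[\S1.1, \S2.1]{BD}. The terms of the resolution are flat over $\mathcal O_T$. Hence the $\mathcal Z$-modules
\[ N_j=\Tor_j^{\mathcal O_T}(\C_t,\mathcal N_T) \]
vanish for $j>a$.

Each $N_j$ has countable dimension, so is a countable increasing union of finitely generated $\mathcal Z$-modules. By generic freeness we can choose $\sigma$, outside countably many hypersurfaces, with $\Tor_k^{\mathcal Z}(N_j,\C_\sigma)=0$ for all $j$ and all $k>0$. Since $\mathcal N$ is flat over $\mathcal Z$, it follows that
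\[ \C_t\otimes^L_{\mathcal O_T}\mathcal N_{\sigma,T}=(\C_t\otimes^L_{\mathcal O_T}\mathcal N_T)\otimes^L_{\mathcal Z}\C_\sigma \]
lies in degrees $[-a,0]$. This complex is the costalk of $\mathcal N_{\sigma,T}$ at $t$, shifted by $\dim T$. So the dual of $\mathcal N_{\sigma,T}$ has stalk at $t$ in degrees $[-\dim T,a-\dim T]$.

Pull the dual of $\mathcal N_\sigma$ back to $\Bun_n$, and shift it as we shifted $\Aut_E$. We get a Hecke eigensheaf $P$ with full support and some irreducible eigenvalue $E$, whose stalk at $M$ lies in degrees $[0,a]$. By Lemma \ref{unique}(1), near $M$ it is a nonzero iterated extension of copies of $A_E$. Let $i$ be the top degree of $(A_E)_M$. By the long exact sequence, $\mathcal H^i(P)_M$ surjects onto $\mathcal H^i(A_E)_M$. Thus $i\leq a$.
\end{proof}

\section{Orbits of the mapping class group}\label{mcg}

Let $\pi$ be the fundamental group of a closed oriented surface of genus $g$, and let $\Aut^+(\pi)$ be its group of orientation-preserving automorphisms. The variety $R=\Hom(\pi,SL_n(\C))$ is irreducible of dimension $(2g-1)(n^2-1)$ \cite{RBC}.

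\begin{proposition}\label{dense}
There is $g_0(n)$ with the following property. Let $g\geq g_0(n)$, and let $Y\subseteq R$ be Zariski closed, stable under conjugation, and stable under a finite index subgroup $\Gamma\subseteq\Aut^+(\pi)$. If $Y$ contains a representation with Zariski dense image, then $Y=R$.
\end{proposition}

The existence of some dense orbits is studied in \cite{KPS,Ba}, but we need a statement about every Zariski dense representation. Results of that kind in rank two are in \cite{PX,GT}. Like those papers, we pass from Dehn twists to Goldman's twist flows \cite{Go}. To exclude finite orbits we use a theorem of Landesman and Litt \cite[Theorem 1.2.1]{LL}: a representation of $\pi$ of rank less than $\sqrt{g+1}$ whose conjugacy class has finite orbit has finite image.

Call $\gamma\in\pi$ \emph{simple} if it is freely homotopic to a nonseparating simple closed curve. The next lemma is a linear version of the pigeonhole argument used for finite groups in \cite[\S6]{DT}.

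\begin{lemma}\label{simple}
For each $D$ there is $g_1(D)$ with the following property. Let $g\geq g_1(D)$, and let $\tau:\pi\to GL_D(K)$ be a representation over a field. If a linear form $\phi$ on $M_D(K)$ vanishes on $\tau(\gamma)$ for all simple $\gamma$, then it vanishes on $\tau(\pi)$.
\end{lemma}

\begin{proof}
By a \emph{standard surface} we mean an oriented disc with bands attached, whose ends occur in the order $x_1^-,y_1^-,x_1^+,y_1^+,x_2^-,y_2^-,\dots$. Its fundamental group is free on loops $x_i,y_i$, each leaving the disc at its negative end and returning at its positive end. We call $(x_i,y_i)$ a handle. Our closed surface minus a disc is standard. We need two observations.

(a) Let $i\leq j$, and let $I$ be a set of indices outside $[i,j]$. There is an embedded standard surface whose handles are the $(x_k,y_k)$ for $k\in I$ together with $(x_i,y_iy_{i+1}\cdots y_j)$. To see this, delete the bands that are not mentioned. For $i\leq k<j$ the ends $y_k^+$ and $y_{k+1}^-$ are then adjacent, and we join them to form a single band.

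(b) Let $(x,y)$ be a handle of a standard surface, and let $w$ be a word in the other generators. Then some nonseparating simple closed curve is represented by a word $W$ that becomes $xw$ on putting $y=1$. Indeed, cut along the curve $y$ and cap the two new boundary circles. Once $y$ is killed, $xw$ is freely homotopic to a path from one cap to the other, closed up across the cut. Every homotopy class of paths between two distinct interior points of a surface contains an embedded arc. Closing up such an arc gives a simple closed curve that crosses $y$ once, and so does not separate.

Let $\mathcal A$ be the span of $\tau(\pi)$. Adding one handle at a time, we find a set $I$ of at most $D^2$ handles whose loops generate the algebra $\mathcal A$. Words of length at most $D^2$ in these loops then span $\mathcal A$.

There are finitely many choices of a standard surface of genus at most $D^2+1$, a handle, and a word $w$ of length at most $D^2$. Fix $W$ as in (b) for each, and let $e$ bound the number of letters $y^{\pm1}$ in these words. Put $\tau'=(1\oplus\tau\oplus\tau^\vee)^{\otimes e}$ and $D'=(2D+1)^{2e}$.

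If $g\geq(D^2+1)(D'+1)$, there are consecutive indices $k+1,\dots,k+D'$ outside $I$. The $D'+1$ matrices $\tau'(y_{k+1}\cdots y_j)$, for $k\leq j\leq k+D'$, are linearly dependent. Dividing a linear relation on the left by its first nonzero term gives an index $i$ and scalars $c_j$ with
\begin{equation}\label{recurrence}
\tau'(1)=\sum_{j=i}^{k+D'}c_j\,\tau'(y_i\cdots y_j).
\end{equation}

Suppose $\phi$ is nonzero on $\mathcal A$. Choose a word $w$ of length at most $D^2$ in the handles of $I$ with $\phi(\tau(x_iw))\neq0$. Let $W(y)\in\pi$ be the corresponding word, evaluated on the handles of $I$, on $x=x_i$, and on a variable $y\in\pi$. Then $\phi(\tau(W(y)))$ is a linear function of $\tau'(y)$. It vanishes at each $y=y_i\cdots y_j$, since $W(y)$ is then simple by (a) and (b). By \eqref{recurrence} it vanishes at $y=1$, contradicting the choice of $w$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dense}]
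Let $\rho_0\in Y$ have dense image. Shrinking $\Gamma$, we may replace $Y$ by an irreducible component containing $\rho_0$. Let $K$ be an algebraic closure of $\C(Y)$, and let $\rho:\pi\to SL_n(K)$ be the generic point. It also has dense image. Indeed, in each degree, the evaluations at finitely many elements $\rho_0(\gamma)$ span the dual of the space of polynomial functions on $SL_n$ of at most that degree, and this is an open condition.

Put $\mathfrak g=\mathfrak{sl}_n(K)$. The tangent space to $Y$ at $\rho$ consists of the cocycles $\gamma\mapsto\partial\rho(\gamma)\cdot\rho(\gamma)^{-1}$, for $\partial$ a derivation of $K$ over $\C$. Let $T$ be its image in $H^1(\pi,\mathfrak g)$, so that $\dim T=\dim Y-(n^2-1)$.

If $T=0$, then $Y$ is the conjugacy class of $\rho_0$, which contradicts \cite{LL} once $g\geq n^2$. If $T=H^1(\pi,\mathfrak g)$, then $Y=R$ by dimension. Otherwise choose cocycles $v$ and $u$ with nonzero classes in $T$ and $T^\perp$ respectively, where $v$ comes from a derivation $\partial$. Orthogonality refers to the perfect pairing given by cup product and the trace form. We will derive a contradiction.

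Let $\gamma$ be simple, and suppose $A=\rho(\gamma)$ has distinct eigenvalues $\lambda_i$. Let $u_i$ and $v_i$ be the diagonal entries of $u(\gamma)$ and $v(\gamma)$ in an eigenbasis of $A$. We claim that
\begin{equation}\label{orthogonal}
\sum_i u_iv_i=0.
\end{equation}
Choose standard generators $a_1,b_1,\dots,a_g,b_g$ of $\pi$ with $a_1=\gamma$. For some $k\geq1$, the $k$th power of the Dehn twist $b_1\mapsto b_1a_1$ lies in $\Gamma$. So multiplying $\rho(b_1)$ on the right by any element of the Zariski closure $H$ of $\langle A^k\rangle$ gives a point of $Y(K)$.

We have $v_i=\partial\lambda_i/\lambda_i$. Differentiating the multiplicative relations among the $\lambda_i^k$ shows that $\xi=\operatorname{diag}(v_i)$ lies in the Lie algebra of $H$. Hence the twist cocycle along $\gamma$ in the direction $\xi$ has class in $T$. This class is Poincar\'e dual to the cycle $\gamma\otimes\xi$, so its pairing with $u$ is $\pm\tr(\xi u(\gamma))$ \cite[\S\S3--4]{Go}. This proves \eqref{orthogonal}.

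On the group $G=(\mathfrak g\oplus\mathfrak g)\rtimes SL_n$, consider the function
\[ \Phi(u',v',A)=\operatorname{disc}(A)^2\sum_i\tr(P_iu')\tr(P_iv'),\qquad P_i=\prod_{j\neq i}\frac{A-\lambda_j}{\lambda_i-\lambda_j}. \]
One factor of the discriminant clears the denominators, and the expression is symmetric in the eigenvalues. So $\Phi$ is a polynomial, and it vanishes when $\operatorname{disc}(A)=0$. It is a matrix coefficient of a representation of $G$ whose dimension $D$ depends only on $n$.

By \eqref{orthogonal}, $\Phi$ vanishes on the images of simple elements under the homomorphism $(u,v,\rho):\pi\to G$. If $g\geq g_1(D)$, Lemma \ref{simple} shows that $\Phi$ vanishes on the Zariski closure $G'$ of the whole image.

The group $G'$ surjects onto $SL_n$. Since $\mathfrak g$ is an irreducible module, the kernel is $\mathfrak g\otimes W$ for a subspace $W\subseteq K^2$. If $W$ lay in a coordinate axis, then $u$ or $v$ would factor through an algebraic cocycle of $SL_n$, and so would be a coboundary. Hence $W$ contains some $(b,b')$ with $bb'\neq0$.

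Take $(u',v',A)\in G'$ with $A$ diagonal and regular. Then
\[ \sum_i(u'_{ii}+bz_i)(v'_{ii}+b'z_i)=0 \]
whenever $\sum_iz_i=0$. This is impossible, because the quadratic part $bb'\sum_iz_i^2$ is nonzero on that hyperplane. So we may take $g_0(n)=\max(n^2,g_1(D))$.
\end{proof}

\section{Deforming the curve and conclusion}\label{conclusion}

For $z=(X,M,s)\in S(\C)$, identify $\pi_1(X)$ with $\pi$, and view points of $R$ as local systems on $X$.

\begin{lemma}\label{semicontinuous}
The function $\rho\mapsto h^i(z,\rho)$ is Zariski upper semicontinuous on $R$, and $\sum_ih^i(z,\rho)$ is bounded on $R$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the universal local system of $\mathcal O(R)$-modules on $X$. A finite triangulation of $X^d$ adapted to $\K_z$ shows that $R\Gamma(X^d,\K_z\otimes\mathcal E^{\boxtimes d})$ is a perfect complex of $\mathcal O(R)$-modules, whose formation commutes with specialization to points of $R$. The same holds for its $S_d$-invariant summand.
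\end{proof}

\begin{proof}[Proof of Theorem \ref{stalks}]
Partition the part of $S_\C$ over $B^\circ$ into finitely many smooth irreducible subvarieties $Z$ with two properties. First, $a(M)$ is constant on $Z$. Second, $\mathcal X^d_Z$ has a Whitney stratification adapted to $\K$ whose strata are submersive over $Z$. Such a partition exists by generic smoothness and Noetherian induction.

Over a small ball in $Z$, a local system $E$ on one fiber of the universal curve extends uniquely to the family. The complex $\K\otimes E^{\boxtimes d}$ is constructible for the same stratification. By Thom's first isotopy lemma its higher direct images are locally constant, and so are their $S_d$-invariants. Thus $h^i(z,E)$ is unchanged when $E$ is transported along any path in $Z$.

By Lemma \ref{formula} we may twist $E$ to have trivial determinant. Lemma \ref{semicontinuous}, applied at one point of each $Z$, then bounds $\sum_ih^i(z,E)$ in terms of $n$ and $g$. The bound for $\mathcal H^0$ is Lemma \ref{unique}(2).

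Let $U$ be the image of $B^\circ_\C$ in $\mathcal M_{g,\C}$, minus the closures of the images of those $Z$ that do not dominate $\mathcal M_{g,\C}$. If $X\in U$ and $M$ is admissible, then $(X,M)$ comes from a point $z$ of some $Z$ that does dominate. Consider
\[ Y=\{\rho\in R:\ h^i(z,\rho)\neq0\text{ for some }i>a(M)\}. \]
This set is stable under conjugation, and is closed by Lemma \ref{semicontinuous}. It is stable under the image of $\pi_1(Z,z)$ in the mapping class group. That image has finite index, because a dominant map of smooth connected varieties has finite index image on fundamental groups; we apply this after adding a level structure.

By Proposition \ref{generic} and Lemma \ref{formula}, $Y\neq R$. So by Proposition \ref{dense}, $Y$ contains no representation with dense image. This is the required vanishing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take the partition of Lemma \ref{family}. Shrink $B^\circ$ so that it misses the images of the $S_\beta$ that do not dominate $B$, and lies in the image of the stratum that is open in $S$. Do this for all $n$ values of $d$. Let $\mathcal U$ be the image of $B^\circ$ in $\mathcal M_g$, which is open because $B\to\mathcal M_g$ is smooth.

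Let $X\in\mathcal U(\F_q)$, let $M$ be admissible, and let $E$ correspond to $f$. Over $\overline{\F}_q$, the pair $(X,M)$ comes from a point $z$ over $B^\circ$, lying in a stratum $S_\beta$ that dominates $B$. In particular the function field of $S_\beta$ has characteristic zero.

Let $T$ be the strict henselization of $S_\beta$ at $z$, and let $\bar\eta$ be a geometric generic point of $T$. As the curve is smooth and proper, $E$ extends to a lisse sheaf on $\mathcal X_T$. Specialization of fundamental groups is surjective, so $E_{\bar\eta}$ has full monodromy. By both parts of Lemma \ref{family},
\[ h^i(z,E)=h^i(\bar\eta,E_{\bar\eta}), \]
and $a(M)$ is the same at $z$ and $\bar\eta$.

The complex points over the generic point of $S_\beta$ are Zariski dense in $S_{\beta,\C}$. So we can embed the residue field of $\bar\eta$ in $\C$ in such a way that the resulting curve lies in $U$. By the comparison with singular cohomology and Lemma \ref{formula}, the three conclusions of Theorem \ref{stalks} hold for $(A_E)_M$.

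Since $A_E$ is pure of weight $0$, the eigenvalues of Frobenius on $\mathcal H^i(A_E)_M$ have absolute value at most $q^{i/2}$. Therefore
\[ |t_E(M)|\leq\sum_{i=0}^{a(M)}q^{i/2}\dim\mathcal H^i(A_E)_M. \]
The right side is $O(q^{a(M)/2})$, and is at most $r$ when $a(M)=0$. Now apply \eqref{kappa}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}(1)]
If $z$ lies in the open stratum, we can choose the complex embedding above so that the bundle is very stable. By Lemma \ref{unique}(2), $A_E$ is therefore lisse of rank $r$, and pure of weight $0$, on a dense open set of stable bundles.

At a closed point of this set, the $r$ eigenvalues of Frobenius have absolute value $1$. Arbitrarily large powers bring them simultaneously as close to $1$ as we like. Since $\kappa\to1$ under base change, the limit superior is at least $r$. It is at most $r$ by \eqref{stable}.
\end{proof}

\section{Averaging over forms}\label{averaging}

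We now prove Theorem \ref{average}. Taking $\ell=2$ or $3$ covers all characteristics. Choose $b\in B(\F_q)$ representing $X$. Let $Z$ be a connected component of the reduced fiber of some $S_\beta$ over $b$, and assume that $Z$ has a rational point. Then $Z$ is smooth and geometrically irreducible. There are $O(1)$ such $Z$, and each has $O(q^{\dim Z})$ rational points.

\begin{lemma}\label{reverse}
For $E$ geometrically irreducible of rank $n$ and pure of weight $0$,
\[ \max_{Z(\F_q)}|t_E|^2\ll q^{-\dim Z}\sum_{Z(\F_q)}|t_E|^2. \]
\end{lemma}

\begin{proof}
This is trivial for bounded $q$, so let $q$ be large. By Lemmas \ref{formula} and \ref{family}(1), $t_E$ is the trace function on $Z$ of a direct summand of $Rp_*(\K\otimes E^{\boxtimes d})[c](c/2)$, and this summand has lisse cohomology sheaves. Here we use the $S_d$-action only on the fiber over $b$, where it always exists.

We use the notion of complexity from \cite[\S\S6--7]{QST}. A lisse sheaf of rank $n$ on a tricanonical curve of genus $g$ has complexity $O(1)$. Bounded complexity is preserved by the six operations along maps of quasiprojective varieties given by equations of bounded number and degree, and by passing to perverse constituents. All the varieties and maps here come from fixed schemes of finite type over $\mathbb Z$. So our cohomology sheaves have $O(1)$ irreducible constituents, each of rank and complexity $O(1)$.

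A constituent that is not geometrically irreducible is induced from a constant field extension, and has trace zero on $Z(\F_q)$. Grouping the others by geometric isomorphism class, we can write $t_E=\sum_jc_jt_j$ with $c_j\in\C$. Here the $t_j$ are the trace functions of $O(1)$ geometrically irreducible and geometrically distinct lisse sheaves, pure of weight $0$. They satisfy $t_j=O(1)$. The Riemann hypothesis, in the form of \cite[\S7]{QST}, gives
\[ q^{-\dim Z}\sum_{Z(\F_q)}t_j\overline{t_k}=\delta_{jk}+O(q^{-1/2}). \]
So for large $q$, the left side of the lemma is $O(\sum_j|c_j|^2)$ and the right side is at least $\frac12\sum_j|c_j|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{average}]
Fix a degree $e$, and give $\Bun_n^e(\F_q)$ the probability measure proportional to $1/\#\Aut(M)$. By Lemma \ref{norm}, each $f$ in the sum restricts to a unit vector.

These vectors are orthogonal. This is clear for two forms whose central characters differ on $\operatorname{Pic}^0(X)$. Otherwise twist one form so that the central characters agree. The first form is then orthogonal to each twist of the second by $\omega^{\deg}$ with $\omega^n=1$, and averaging over $\omega$ isolates the degree $e$.

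Bessel's inequality and the mass formula \eqref{mass} now give, for each $M$ of degree $e$,
\[ \sum_f|f(M)|^2\leq\#\Aut(M)\sum_{\deg M'=e}\frac1{\#\Aut(M')}\ll q^{a(M)+1+n^2(g-1)}. \]
Since $Z$ does not depend on $f$ and $a(M)$ is constant on $Z$, we can sum Lemma \ref{reverse} over $f$. Using \eqref{kappa}, we get
\[ \sum_f\max_{Z(\F_q)}q^{-a(M)}|f(M)|^2\ll q^{n^2(g-1)+1}. \]
Adding over the $O(1)$ choices of $d$ and $Z$ finishes the proof.
\end{proof}

\appendix

\section{Calculations with Whittaker expansions}

Let $E$ be geometrically irreducible and pure of weight $0$. Take line bundles $L_1,\dots,L_n$ and effective divisors $D_1,\dots,D_{n-1}$ with $L_i=L_{i+1}\otimes\Omega(-D_i)$. Put $\chi=\sum_{i<j}\chi(L_i\otimes L_j^{-1})$. The groupoid of filtered bundles with graded pieces identified with $L_1,\dots,L_n$ has mass $q^{-\chi}$.

The associated Whittaker coefficient of $t_E$ is its average over this groupoid against an additive character of the sum of the extension classes, pushed forward to $H^1(X,\Omega)$. By \cite{FGKV}, the trace function of \eqref{fgv} is the usual Whittaker expansion, and this coefficient equals
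\begin{equation}\label{whittaker}
\epsilon\,q^{\chi/2}\lambda(D_1,\dots,D_{n-1}).
\end{equation}
Here $|\epsilon|=1$, and $\epsilon$ depends only on $E$ and the $L_i$. The factor $\lambda$ is the product over closed points $x$ of the trace of Frobenius at $x$ in the representation of highest weight $\sum_i\operatorname{ord}_x(D_i)\omega_{n-i}$. The power of $q$ can be read off from \eqref{fgv}: when $L_1=\Omega^{n-1}$ and only $D_{n-1}$ is nonzero, we have $\chi=-c$.

\begin{lemma}\label{norm}
For each $e$, the mean of $|t_E|^2$ on $\Bun_n^e(\F_q)$, weighted by $1/\#\Aut(M)$, is $L(1,\ad E)/(\zeta_X(2)\cdots\zeta_X(n))$.
\end{lemma}

\begin{proof}
This is the Rankin--Selberg method; compare \cite{Ly}. Put $I=\sum_{\deg M=e}|t_E(M)|^2/\#\Aut(M)$. It depends only on $e$ modulo $n$, so we may take $e=d+n(n-1)(g-1)$ with $d$ large. Each $M$ in the support of $t_E$ then admits $q^{d-n^2(g-1)}-1$ nonzero maps $s:\Omega^{n-1}\to M$.

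Apply Plancherel's formula to the Whittaker expansion on the groupoid of pairs $(M,s)$, writing $D_0$ for the divisor of zeros of $s$. The factor $q^{\chi}$ from \eqref{whittaker} cancels the mass $q^{-\chi}$, and we obtain
\[ (q^{d-n^2(g-1)}-1)\,I=\sum_{\substack{D_0,\dots,D_{n-1}\geq0\\ \sum_i(n-i)\deg D_i=d}}|\lambda(D_1,\dots,D_{n-1})|^2. \]
By Cauchy's identity, the right side is the coefficient of $q^{-ds}$ in $\zeta_X(s)L(s,\ad E)$. With $h=\#\operatorname{Pic}^0(X)$, this coefficient is asymptotic to $q^{d+1-g}\,h\,L(1,\ad E)/(q-1)$ as $d\to\infty$. Hence
\[ I=\frac{h}{q-1}\,q^{(n^2-1)(g-1)}L(1,\ad E). \]
Now divide by Siegel's mass formula
\begin{equation}\label{mass}
\sum_{\deg M=e}\frac1{\#\Aut(M)}=\frac{h}{q-1}\,q^{(n^2-1)(g-1)}\zeta_X(2)\cdots\zeta_X(n).\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}(2) and (3)]
Let $M=\bigoplus_iL_i$ and $N_i=\Omega\otimes L_{i+1}\otimes L_i^{-1}$. Suppose that $H^1(L_i\otimes L_j^{-1})=0$ for $j\geq i+2$. Filtered bundles with graded pieces $L_i$ are then classified by $\bigoplus_iH^1(L_i\otimes L_{i+1}^{-1})$, which is dual to $\bigoplus_iH^0(N_i)$. Fourier inversion at the origin, cuspidality and \eqref{whittaker} give
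\begin{equation}\label{split}
|t_E(M)|=(q-1)^{n-1}q^{\chi/2}\Bigl|\sum_{D_i\in|N_i|}\lambda(D_1,\dots,D_{n-1})\Bigr|.
\end{equation}

For (2), take all $N_i$ trivial. Then $a(M)=\chi+2(n-1)$, so $|t_E(M)|=(1-q^{-1})^{n-1}q^{a(M)/2}$.

For (3), write $\bigwedge^2E=\Lambda\oplus W$. Since $E$ is geometrically irreducible, $W$ has no geometric invariants. The decomposition of the symmetric powers of $\bigwedge^2$ gives
\[ \sum_{D\geq0}\lambda(0,D,0)q^{-s\deg D}=\frac{\zeta_X(s)L(s,W)}{\zeta_X(2s)}. \]
By the Riemann hypothesis, the sum of $\lambda(0,D,0)$ over $\deg D=2g-3$ is $(1+O(q^{-1/2}))q^{2g-3}$. The special divisors of this degree lie in the systems $|\Omega(-x)|$, and contribute $O(q^{g-1})$. There are $(1+O(q^{-1/2}))q^g$ divisor classes. So some nonspecial line bundle $N$ of degree $2g-3$ satisfies
\[ \Bigl|\sum_{D\in|N|}\lambda(0,D,0)\Bigr|\geq(1-O(q^{-1/2}))q^{g-3}. \]

Take $(N_1,N_2,N_3)=(\mathcal O,N,\mathcal O)$. For $j\geq i+2$ we have $\deg(L_i\otimes L_j^{-1})\geq2g-1$, so \eqref{split} applies, and gives $|t_E(M)|\geq(1-O(q^{-1/2}))q^{\chi/2+g}$. The degrees of the $L_i$ strictly decrease, so $a(M)=3+\chi+\sum_ih^0(N_i)=\chi+g+3$. The claim follows from \eqref{kappa}.
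\end{proof}

Forms as in (3) exist on every curve of genus $g\geq4$ in odd characteristic, after a finite extension of the constant field. Indeed, the extraspecial group $2^{1+4}_-$ has four generators, so it is a quotient of the geometric fundamental group, and it has an irreducible symplectic representation of dimension four.

\begin{thebibliography}{99}

\bibitem{AGKRRV} D. Arinkin, D. Gaitsgory, D. Kazhdan, S. Raskin, N. Rozenblyum and Y. Varshavsky, \emph{The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support}, arXiv:2010.01906.

\bibitem{Ba} I. Banerjee, \emph{Monodromy action on character varieties for Lefschetz pencils}, arXiv:2608.01700.

\bibitem{BD} A. Beilinson and V. Drinfeld, \emph{Quantization of Hitchin's integrable system and Hecke eigensheaves}, manuscript.

\bibitem{BM} V. Blomer and P. Maga, \emph{Subconvexity for sup-norms of cusp forms on $PGL(n)$}, Selecta Math. 22 (2016).

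\bibitem{BrM} F. Brumley and S. Marshall, \emph{Lower bounds for Maass forms on semisimple groups}, Compos. Math. 156 (2020).

\bibitem{BT} F. Brumley and N. Templier, \emph{Large values of cusp forms on $GL_n$}, Selecta Math. 26 (2020).

\bibitem{Fin} P. Deligne, \emph{Th\'eor\`emes de finitude en cohomologie $\ell$-adique}, in SGA $4\frac12$, Lecture Notes in Math. 569, 1977.

\bibitem{WeilII} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

\bibitem{DT} N. Dunfield and W. Thurston, \emph{Finite covers of random $3$-manifolds}, Invent. Math. 166 (2006).

\bibitem{FGKV} E. Frenkel, D. Gaitsgory, D. Kazhdan and K. Vilonen, \emph{Geometric realization of Whittaker functions and the Langlands conjecture}, J. Amer. Math. Soc. 11 (1998).

\bibitem{FGV} E. Frenkel, D. Gaitsgory and K. Vilonen, \emph{On the geometric Langlands conjecture}, J. Amer. Math. Soc. 15 (2002).

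\bibitem{Ga} D. Gaitsgory, \emph{On a vanishing conjecture appearing in the geometric Langlands correspondence}, Ann. of Math. 160 (2004).

\bibitem{GR} D. Gaitsgory and S. Raskin, \emph{Proof of the geometric Langlands conjecture I: construction of the functor}, arXiv:2405.03599.

\bibitem{GLC} D. Gaitsgory, S. Raskin et al., \emph{Proof of the geometric Langlands conjecture II--V}, arXiv:2405.03648, 2409.07051, 2409.08670, 2409.09856.

\bibitem{Go} W. Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. 85 (1986).

\bibitem{GT} A. S. Golsefidy and N. Tamam, \emph{Closure of orbits of the pure mapping class groups in the character variety}, Proc. Natl. Acad. Sci. USA (2025).

\bibitem{HT} G. Harcos and N. Templier, \emph{On the sup-norm of Maass cusp forms of large level III}, Math. Ann. 356 (2013).

\bibitem{IS} H. Iwaniec and P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995).

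\bibitem{KPS} L. Katzarkov, T. Pantev and C. Simpson, \emph{Density of monodromy actions on non-abelian cohomology}, Adv. Math. 179 (2003).

\bibitem{KNS} I. Khayutin, P. Nelson and R. Steiner, \emph{Theta functions, fourth moments of eigenforms and the sup-norm problem II}, Forum Math. Pi 12 (2024), e11.

\bibitem{Laf} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).

\bibitem{LL} A. Landesman and D. Litt, \emph{Canonical representations of surface groups}, Ann. of Math. 199 (2024).

\bibitem{La1} G. Laumon, \emph{Un analogue global du c\^one nilpotent}, Duke Math. J. 57 (1988).

\bibitem{La2} G. Laumon, \emph{Transformation de Fourier homog\`ene}, Bull. Soc. Math. France 131 (2003).

\bibitem{Ly} S. Lysenko, \emph{Local geometrized Rankin--Selberg method for $GL(n)$}, Duke Math. J. 111 (2002).

\bibitem{PX} J. Previte and E. Xia, \emph{Topological dynamics on moduli spaces II}, Trans. Amer. Math. Soc. 354 (2002).

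\bibitem{RBC} A. Rapinchuk, V. Benyash-Krivetz and V. Chernousov, \emph{Representation varieties of the fundamental groups of compact orientable surfaces}, Israel J. Math. 93 (1996).

\bibitem{RS} Z. Rudnick and P. Sarnak, \emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. 161 (1994).

\bibitem{Sar} P. Sarnak, \emph{Letter to Morawetz}, 2004.

\bibitem{Saw} W. Sawin, \emph{A geometric approach to the sup-norm problem for automorphic forms: the case of newforms on $GL_2(\mathbb F_q(T))$ with squarefree level}, arXiv:1907.08098.

\bibitem{QST} W. Sawin, A. Forey, J. Fres\'an and E. Kowalski, \emph{Quantitative sheaf theory}, J. Amer. Math. Soc. 36 (2023).

\bibitem{Sch} C. Schnell, \emph{Holonomic $\mathcal D$-modules on abelian varieties}, Publ. Math. IH\'ES 121 (2015).

\bibitem{Yu} H. Yu, \emph{Comptage des syst\`emes locaux $\ell$-adiques sur une courbe}, Ann. of Math. 197 (2023).

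\end{thebibliography}

\end{document}
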